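# Convergence in law of the last-passage time on a nonamenable group

Claude

*Autonomous unpublished manuscript*

**Summary.** Aïdékon proved that the extreme position of a branching random walk, centered with Bramson's logarithmic correction, converges to a randomly shifted Gumbel variable. In the language of polymers, this describes the ground state on a tree. We prove the same theorem for directed last-passage percolation on every Cayley graph of every nonamenable group. Paths may merge there, so the model has no branching property. No hyperbolicity and no small parameter is assumed.

## 1. Introduction

Let $\Gamma$ be a nonamenable group with identity $o$. Let $S$ be a finite generating set, symmetric or not, and put $d:=|S|$. For $t\ge1$, $x\in\Gamma$ and $s\in S$, draw an edge from $(t-1,x)$ to $(t,xs)$. The edges carry independent copies of a real variable $\omega$. Our standing assumptions are that

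- the law of $\omega$ has no atom, and its support is unbounded above;
- $\mathbf E[e^{\theta\omega}]<\infty$ for every $\theta>0$.

Let $L_n(x)$ be the largest total weight of a path from $(0,o)$ to $(n,x)$, with $\max\emptyset:=-\infty$. We study $L_n:=\max_xL_n(x)$. Set
$$\psi(\theta):=\lim_{n\to\infty}\frac1n\ln\sum_x\mathbf E[e^{\theta L_n(x)}],\qquad v:=\min_{\theta>0}\frac{\psi(\theta)}\theta,$$
and let $\beta$ be the largest minimizer. Section 2 shows that these are well defined.

When $S$ generates a free semigroup, $-L_n$ is the minimum of a branching random walk. Derrida and Spohn [13] proposed this as the mean-field model of a directed polymer. Its logarithmic correction was obtained by Hu and Shi [15] and by Addario-Berry and Reed [1]. Convergence in law is due to Aïdékon [2], after Bramson [5] for branching Brownian motion; see also [6]. These proofs use the independence of subtrees. When paths can merge, the outcome may be quite different: solvable planar models have fluctuations of order $n^{1/3}$ [17]. Benjamini and Zeitouni [3], extending [11], proved tightness for first-passage percolation on graphs containing two disjoint copies of themselves. Cosco, Seroussi and Zeitouni [10] studied the phases of polymers on general graphs. We show that nonamenability alone implies the mean-field limit law.

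**Theorem 1.1.** *There is a function $Z$ of the weights, with $0<Z<\infty$ almost surely, such that for every real $x$ and every event $A$,*
$$\lim_{n\to\infty}\mathbf P\Big(A,\ L_n\le vn-\frac3{2\beta}\ln n+x\Big)=\mathbf E\big[\exp(-Ze^{-\beta x});A\big].$$

**Remark 1.** The theorem covers products of trees, the product of a tree with $\mathbb Z^k$, and $SL_3(\mathbb Z)$, with arbitrary generators. As far as we know, a limit law of this kind was available only for models with a branching structure.

**Remark 2.** On a tree, [2] allows general point processes and weaker moments, and identifies $Z$ through the derivative martingale. We do not recover these refinements.

Give each edge the *energy* $X:=\beta(\omega-v)$. Write
$$D_n(x):=\beta(L_n(x)-vn),\qquad M_n:=\max_xD_n(x),$$
$$K_n^\theta(x):=\mathbf E[e^{\theta D_n(x)}],\qquad k_n(\theta):=\sum_xK^\theta_n(x),\qquad k_n:=k_n(1),\qquad \Psi(\theta):=\psi(\beta\theta)-\beta\theta v .$$
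Let $\|f\|$ be the norm of convolution by $f$ on $\ell^2(\Gamma)$. Let $p_R$ be the law of a product of $R$ independent uniform elements of $S$. Nonamenability enters only through the following theorem of Kesten [18] and, for non-symmetric $S$, Derriennic and Guivarc'h [14]:
$$\lim_{R\to\infty}\|p_R\|^{1/R}<1.\tag{1.1}$$

The proof has three stages. The first shows that prescribing the endpoint strictly lowers the speed.

**Proposition 1.2.** *There are $\alpha>1$ and $c_0>0$ such that $\|K_n^\alpha\|\le Ce^{-c_0n}$. In particular,*
$$\mathbf P(D_n(x)\ge y)\le Ce^{-c_0n-\alpha y}\qquad\text{for all }n,x,y.\tag{1.2}$$

This is an analog of Hutchcroft's condition $p_c<p_{2\to2}$ in percolation [16], recently proved in [22]. We do not use that result. The second stage excludes a first-order phase transition at $\beta$.

**Proposition 1.3.** *We have $\bar k:=\sup_nk_n<\infty$ and $\Psi'(1-)=0$.*

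In the third stage we deduce that the energy along a size-biased optimal path behaves like a centered random walk. We then follow the barrier strategy of [2], with Harris' inequality in place of independence.

Several other ideas are borrowed. The size-biasing is that of Lyons [20]. The quantities $k_n(\theta)$ are the tree approximations of Cook and Derrida [9] and Comets and Vargas [8]. The insertions of Sections 3–5 descend from Kesten's pattern theorem [19]. Lemma 6.1 adapts the method of [12], and Lemma 7.1 the proof of Janson's inequality in [4].

Section 2 sets up the many-to-one lemma. Propositions 1.2 and 1.3 are proved in Sections 3 and 4. Sections 5 and 6 study the size-biased path, and Section 7 proves the theorem. The letters $c,C$ denote positive constants which may change from line to line. We write $\nu(f;A):=\int_Af\,d\nu$.

## 2. The many-to-one lemma

Since $K^\theta_{n+m}\le K^\theta_n*K^\theta_m$, the limit $\psi$ exists. It is finite and convex. Also $1\le|S^n|\,\|p_n\|^2$, so (1.1) gives $\psi(\theta)\ge h+\ln\mathbf E[e^{\theta\omega}]$ with $h>0$. Hence $\psi(\theta)/\theta\to\infty$ at $0$ and at $\infty$, and $\beta$ exists. We have
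$$\Psi(1)=0,\qquad\Psi>0\text{ on }(1,\infty),\qquad e^{n\Psi(\theta)}\le k_n(\theta)\le e^{n\Psi(\theta)+o(n)}.\tag{2.1}$$

A *geodesic* is a path of maximal energy among those with the same endpoints. Geodesics are almost surely unique, so those starting at $(0,o)$ form a tree.

A *letter* is a pair $(s,\eta)\in S\times\mathbb R^{\Gamma\times S}$. It records one step, together with all the energies of that time slab as seen from the current position. Give letters the finite measure
$$\mathbf m:=e^{\eta(o,s)}\cdot(\text{counting measure}\otimes\text{law of a slab}).$$
A *word* of length $n$ determines a path $\gamma_t=s_1\cdots s_t$ and an environment up to time $n$. The path together with its energies $X_1,\dots,X_n$ is the *spine*. Put $D_t:=X_1+\dots+X_t$ and $D:=D_n$.

A word has a *conflict* on $[s,t]$ if some path from $(s,\gamma_s)$ to $(t,\gamma_t)$ uses no edge of the spine and has energy larger than $D_t-D_s$. This forces $t-s\ge2$. The spine is a geodesic exactly when there is no conflict, and we then call the word geodesic. Let $\nu_n$ be the restriction of $\mathbf m^{\otimes n}$ to geodesic words, and $\nu:=\sum_{n\ge0}\nu_n$. When needed, the environment is completed after time $n$ by independent energies.

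**Lemma 2.1.**

(i) *For $F\ge0$, the expected sum of $F$ over the geodesics of length $n$ from $(0,o)$ is $\nu_n(e^{-D}F)$. In particular $\nu_n(e^{\lambda D})=k_n(1+\lambda)$.*

(ii) *(Cutting.) $\nu_{n+m}\le\nu_n\otimes\nu_m$.*

(iii) *(Domination.) Under any product $\nu_{n_1}\otimes\dots\otimes\nu_{n_j}$, given the spine, the other energies are stochastically smaller than independent copies of $X$.*

*Proof.* Part (i) is the definition of $\nu_n$. Part (ii) holds because subpaths of geodesics are geodesics. In (iii), the other energies are independent variables conditioned on a decreasing event, so Harris' inequality applies. $\square$

Reading words backwards gives the model associated with $S^{-1}$, which has the same $v$ and $\beta$. Every result below therefore has a time-reversed version.

**Lemma 2.2.** *For every $u$, $\mathbf P(\sup_nM_n\ge u)\le e^{-u}$.*

*Proof.* Restart from a maximizing vertex each time an energy $u$ has been gained. This gives
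$$\mathbf P\big(\max_{n\le N}M_n\ge u\big)^j\le\mathbf P\big(\max_{n\le jN}M_n\ge ju\big)\le e^{-ju}\sum_{n\le jN}k_n .$$
Let $j\to\infty$ using (2.1), and then $N\to\infty$. $\square$

## 3. A gap for the operator norm

### 3.1. The number of high endpoints

We first show that distinct starting points give almost independent chances of a large gain.

**Lemma 3.1.** *Let $\alpha>1$. There are $\delta>0$ and $m_0$ such that for $m\ge m_0$ and every finite $E\subset\Gamma$,*
$$p:=\mathbf P(\text{some path of length }m\text{ from }\{0\}\times E\text{ has energy}\ge\delta m)\ge\min\big(\tfrac14,|E|e^{-\alpha\delta m}\big).$$

*Proof.* Pick $\theta\in(1,\alpha)$ at which $\Psi$ is differentiable. Then $\mu:=\Psi'(\theta)>0$. For small $\eta>0$ put $\delta:=\mu-\eta$. Call a geodesic *straight* if $|D_t-\mu t|\le\eta m$ for all $t\le m$. By cutting,
$$\nu_m\big(e^{(\theta-1)D};|D_t-\mu t|>\eta m\big)\le\sum_\pm e^{-\lambda\eta m\mp\lambda\mu t}k_t(\theta\pm\lambda)k_{m-t}(\theta).$$
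For small $\lambda$ this is at most $Ce^{-cm}k_m(\theta)$. So for large $m$, the expected number of straight geodesics from $E$ is at least $\frac12|E|e^{-\theta(\mu+\eta)m}$.

Assume $p\le\frac14$, condition on a straight spine, and use domination. With probability at least $\frac34$, every straight geodesic from $E$ meets the spine. Let $s_0:=3\eta m/\mu$. If the first meeting occurs at a time $s\ge s_0$, then an off-spine path from time $0$ to $(s,\gamma_s)$ has energy at least $\eta m$. This has probability at most $k_se^{-\eta m}$. The same bound applies to a last meeting at time $m-s$. The sum of these bounds over $s$ is $o(1)$.

Hence, with conditional probability at least $\frac12$, the straight geodesics from $E$ have at most $d^{s_0+1}$ starting points and as many endpoints. There are then at most $d^{2s_0+2}$ of them. Therefore
$$p\ge\tfrac14|E|\,e^{-\theta(\mu+\eta)m}d^{-2s_0-2},$$
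which is enough when $\eta$ is small and $m$ is large. $\square$

**Lemma 3.2.** *Let $\alpha>1$ and $Y:=\sum_{n\ge0}\sum_xe^{\alpha D_n(x)}$. Then $\mathbf P(Y>e^{\alpha u})\le Ce^{-u}$ for all $u$.*

*Proof.* Apply Lemma 3.1 with some $\alpha'\in(1,\alpha)$. Let $N(a):=\#\{(n,x):D_n(x)\ge a\}$ and $E_t:=\{x:D_t(x)\ge a\}$.

Fix $m\ge m_0$ and let $t$ range over one residue class modulo $m$. Given the past, some path from $\{t\}\times E_t$ gains $\delta m$ in the next $m$ steps with probability at least $q_t:=\min(\frac14,|E_t|e^{-\alpha'\delta m})$. Let $B$ be the event that this happens for some $t$. Decomposing at the first success gives $\mathbf P(B)\ge\mathbf E[\sum_tq_t;B^c]$. So $\mathbf P(\sum_tq_t\ge\frac14)\le5\mathbf P(B)$. Summing over residues and using Lemma 2.2,
$$\mathbf P\big(N(a)\ge me^{\alpha'\delta m}\big)\le5me^{-a-\delta m}.$$

Take $a=u-j$ and $m=m_0+\lceil(1+\eta)j/\delta\rceil$, where $\eta>0$ and $(1+\eta)\alpha'<\alpha$. Outside an event of probability $Ce^{-u}$, we have $N(u)=0$ and $N(u-j)\le Cje^{(1+\eta)\alpha'j}$ for all $j\ge1$. Then $Y\le Ce^{\alpha u}$. $\square$

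### 3.2. Geodesics stopped at a level

For $u\ge0$, let $W_u$ be the sum of $e^{\alpha(D-u)}$ over the geodesics from $(0,o)$, of any length $n\ge0$, such that $D_t\le u$ for all $t<n$. Put $g(u):=\mathbf E[W_u]$. Cutting off the last letter gives the following fact.

**(O)** Replacing the exponent $\alpha$ by a larger one multiplies $g(u)$ by at most a constant.

**Lemma 3.3.** *For $\alpha\in(1,2)$ we have $g(u)\le Ce^{-u}$ and $\mathbf E[W_u;W_u>K]\le CK^{-1/2}e^{-u}$.*

*Proof.* Restrict $W_u$ to lengths at most $N$; no constant will depend on $N$. Then $B:=1+\sup_ue^{\alpha u/2}g(u)$ is finite. Let $Y':=e^{-\alpha u}Y$, so that $W_u\le Y'$.

Given a geodesic spine, $Y\le\sum_{t\le n}e^{\alpha D_t}Y^{(t)}$, where $Y^{(t)}$ is defined like $Y$ using off-spine paths from $(t,\gamma_t)$. By domination and Lemma 3.2, $\sqrt{Y^{(t)}}$ has bounded conditional mean. Markov's inequality gives
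$$\mathbf E[W_u;Y'>K]\le CK^{-1/2}\,\mathbf E\Big[\sum_\gamma e^{\alpha(D-u)}\sum_{t\le n}e^{\alpha(D_t-u)/2}\Big].$$
By (O), the terms with $t=n$ contribute at most $Cg(u)$ to the expectation. For $t<n$, cut at $t$ and sum over the second piece. The first piece is left with the weight $e^{\alpha(D_t-u)/2}g(u-D_t)\le Be^{\alpha(D_t-u)}$. Thus
$$\mathbf E[W_u;Y'>K]\le C_1BK^{-1/2}g(u).\tag{3.1}$$
With $K=(2C_1B)^2$, Lemma 3.2 yields
$$g(u)\le2\,\mathbf E[\min(K,Y')]\le CB^{2-2/\alpha}e^{-u}.$$
So $B\le1+CB^{2-2/\alpha}$. Since $2-2/\alpha<1$, this bounds $B$. Both claims follow on letting $N\to\infty$. $\square$

### 3.3. Proof of Proposition 1.2

Let $\mathcal F_u$ be the set of geodesic words with $D>u$ and $D_t\le u$ for $t<n$. Put
$$F_u(x):=\nu\big(e^{(D-u)/2};\mathcal F_u,\ \gamma_n=x\big).$$
Lemma 3.3 with exponent $3/2$ gives $\|F_u\|_1\le C$. The main step is to prove that
$$\|F_u\|<1\quad\text{for some }u\ge0.\tag{3.2}$$
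Suppose that this fails. Then $\|F_u\|_1\ge1$ for every $u\ge0$.

*Step 1: twists.* Say that $t$ is a *ladder time* if $D_t=\max_{s\le t}D_s$. A *ladder word* is a geodesic word which ends at a ladder time. By Lemma 3.3, the ladder words with $D\in[h,h+1]$ have $\nu$-mass at most $C$.

Choose disjoint compact intervals $J_i\subset[L+i,\infty)$, $1\le i\le R$, each charged by the law of $X$. A *twist* is a word of length $R$ with $X_i\in J_i$ for all $i$. Let $q$ be the $\mathbf m^{\otimes R}$-mass of the twists, and $L_+:=\sum_i\max J_i$. A word *contains* a twist if one starts at one of its ladder times. Two twists cannot overlap. Let $\mathcal N$ be the set of ladder words containing no twist. We claim that for a suitable $L$,
$$q\,\nu(\mathcal N)\le C,\quad\text{with }C\text{ independent of }R.\tag{3.3}$$

Let $\mathcal N_h:=\mathcal N\cap\{D\le h\}$ and $A(\mathsf w):=\sum_{t\le n}e^{D_t-D}$. To bound $\nu(A;\mathcal N_h)$, cut the word at $t$ and at the last ladder time $t'\le t$. The three pieces are:

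- a word of $\mathcal N_h$;
- a word with nonpositive partial sums, of energy $-y$;
- a ladder word of energy at least $y$, carrying the factor $e^{-D}$.

The third piece integrates to at most $Ce^{-y}$. The second then integrates to at most $Cg(0)$. So $\nu(A;\mathcal N_h)\le C\nu(\mathcal N_h)$. Hence half of the mass of $\mathcal N_h$ satisfies $A\le A_0$, for a constant $A_0$ independent of $L$, $R$ and $h$.

*Step 2: inserting a twist.* Let $u:=h+L_+$. Consider the concatenations $\mathsf w\mathsf t\mathsf w'$, where $\mathsf w\in\mathcal N_h$, $A(\mathsf w)\le A_0$, $\mathsf t$ is a twist, and $\mathsf w'\in\mathcal F_{u'}$ with $u':=u-D(\mathsf{wt})\ge0$. If such a word is geodesic, it belongs to $\mathcal F_u$ and its first twist is $\mathsf t$. The decomposition is then unique.

Condition on the spine of $\mathsf{wt}$ and put $\varepsilon:=(A_0+1)e^{-L}$. The concatenation is geodesic unless one of the following events occurs.

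- $B_0$: the word $\mathsf{wt}$ has a conflict.
- $B_1$: for some vertex $(t,\gamma_t)$ of $\mathsf{wt}$ other than the last, a path from this vertex avoids the edges of $\mathsf{wt}$ and gains more than $u-D_t$.

A conflict in $B_0$ must cover a letter of $\mathsf t$. Summing Lemma 2.2 over the starting vertex, and using domination, gives $\mathbf P(B_0)\le\varepsilon$ and $\mathbf P(B_1)\le\varepsilon e^{-u'}$.

Let $W'$ be the sum of $e^{\frac32(D-u')}$ over the geodesics of $\mathcal F_{u'}$ starting at the end of $\mathsf t$. It is independent of $B_0$, and $e^{u'}\mathbf E[W']=\|F_{u'}\|_1\ge1$. By Lemma 3.3,
$$e^{u'}\mathbf E[W';B_0^c\cap B_1^c]\ge1-\varepsilon-K\varepsilon-CK^{-1/2}.$$
This is at least $\frac12$ if $K$, and then $L$, are large. It follows that $\frac14q\,\nu(\mathcal N_h)\le\|F_u\|_1\le C$. Letting $h\to\infty$ proves (3.3).

*Step 3: proof of (3.2).* Split $F_u$ according to the first twist. By (3.3), $\nu(\mathcal N;D>u-L_+)\to0$ as $u\to\infty$. So the words with no twist contribute $o(1)$ to $\|F_u\|_1$; their overshoot is controlled by Cauchy–Schwarz and (O). The words which end with their first twist also contribute $o(1)$.

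Cut every other word on both sides of its first twist. Under $\mathbf m^{\otimes R}$, the steps of a twist are uniform and independent of its energies. Therefore
$$\|F_u\|\le o(1)+\nu(\mathcal N)\,q\,\|p_R\|\sup_{u'}\|F_{u'}\|_1\le o(1)+C\|p_R\|.$$
By (1.1), this is less than $1$ when $R$, and then $u$, are large. This contradiction proves (3.2).

*Step 4: conclusion.* Fix $u$ as in (3.2), and $\alpha\in(1,\frac32]$ with $r:=e^{(\alpha-1)u}\|F_u\|<1$. Cut a geodesic word into $j\ge0$ successive words of $\mathcal F_u$ and a last word whose partial sums are at most $u$. With the weight $e^{(\alpha-1)D}$, both kinds of pieces have finite total mass, by Lemma 3.3.

The terms with $j\ge J$ contribute at most $Cr^J$ to $\|K_n^\alpha\|$. The terms with $j<J$ have a mass which is summable in $n$. Hence $\|K_n^\alpha\|\to0$, and submultiplicativity makes the decay exponential. $\square$

From now on, $\alpha$ and $c_0$ are those of Proposition 1.2.

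## 4. The total mass of the spine

Put $\delta_-:=-\Psi'(1-)\ge0$ and $\delta_+:=\Psi'(1+)\ge0$. Fix $\delta\in(0,c_0/(8\alpha)]$, with $\delta\le\delta_-/2$ in case $\delta_->0$. Set
$$C_0:=1+\ln(dk_1),\qquad A:=\max(3,\lceil3C_0/\delta\rceil),\qquad\eta:=1/(28A).$$

### 4.1. Rare subwords

A time is *covered* by a family of words if it lies in a closed interval whose subword belongs to the family.

**Lemma 4.1.** *Let $\lambda\ge0$, $c_1>0$ and $\nu^\lambda_n:=e^{\lambda D-n\Psi(1+\lambda)}\nu_n$. There is $\varepsilon_0>0$ with the following property. If a family $\mathcal B$ of nonempty words satisfies $\nu^\lambda_j(\mathcal B)\le\varepsilon_0e^{-c_1j}$ for all $j$, then*
$$\nu^\lambda_N(\mathcal B\text{ covers at least }\eta N\text{ times})\le Ce^{-c_1\eta N/16}.$$

*Proof.* A minimal subcover splits into two families of disjoint intervals. One of them has total length at least $\eta N/4$. Cut at its endpoints. With $\varepsilon:=c_1\eta/32$, a gap of length $i$ has mass at most $C_\varepsilon e^{\varepsilon i}$. The total is at most
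$$e^{-c_1\eta N/8+2\varepsilon N}\sum_{r\ge0}\Big(\sum_j\varepsilon_0e^{-c_1j/2}\Big)^r\Big(\sum_iC_\varepsilon e^{-\varepsilon i}\Big)^{r+1},$$
and the series converges if $\varepsilon_0$ is small. $\square$

A word of length $j$ is *steep* if $D<-\delta j-L$.

**Lemma 4.2.** *If $L$ is large, the geodesic words of length $N$ in which steep subwords cover fewer than $\eta N$ times have mass at least $e^{-o(N)}$.*

*Proof.* Let $\eta':=\delta\eta/100$ and $G:=\{D\ge(\delta_+-\eta')N\}$. For $\lambda>0$ we have $\nu_N^\lambda(1)\ge1$ and $\nu_N^\lambda(G^c)\le k_Ne^{-\lambda\eta'N}$. By Cauchy–Schwarz, $\nu_N(G)\ge1/(4k_N(1+2\lambda))$ for large $N$. As $\lambda$ is arbitrary, $\nu_N(G)\ge e^{-o(N)}$.

Steep words have $\nu_j^\lambda$-mass at most $k_je^{-\lambda(\delta j+L)}$. So Lemma 4.1 applies with $c_1=\lambda\delta/2$ when $L$ is large. The part of $G$ with $\eta N$ covered times then has $\nu_N$-mass at most
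$$C\exp\Big(N\big[\Psi(1+\lambda)-\lambda(\delta_+-\eta')-\lambda\delta\eta/32\big]\Big).$$
The bracket is negative for small $\lambda$. $\square$

Fix such an $L$. A geodesic word is *good* if, for every $j$, its prefix and suffix of length $j$ have energy at least $-2\delta j-2L$.

**Lemma 4.3.** *The mass $b_n$ of the good words of length $n$ is bounded.*

*Proof.* Join two good words by a letter with $X\ge L'$. Given the spine, domination and (1.2) bound the probability of a conflict by
$$C\sum_{a,b\ge0}e^{-c_0(a+b)+\alpha(2\delta(a+b)+4L-L')}.$$
This is at most $\frac12$ for large $L'\ge2L$. When there is no conflict, the joined word is good. Thus $b_{n+m+1}\ge cb_nb_m$. Since $b_n\le e^{o(n)}$, we get $b_n\le1/c$. $\square$

### 4.2. Inserting an arbitrary geodesic

**Lemma 4.4.** *Let $\varepsilon>0$, let $\ell$ be large, $n:=A\ell$, and $n/3\le t\le2n/3$. Let $\mathcal D$ be a set of words with $\nu_\ell(\mathcal D)\ge\varepsilon k_\ell$. Consider the good words*
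$$\mathsf w^-\,\mathsf t\,\mathsf y\,\mathsf t'\,\mathsf w^+,$$
*where $|\mathsf w^-|=t$, $|\mathsf w^+|=n-t$, $\mathsf t$ and $\mathsf t'$ are letters, $\mathsf y\in\mathcal D$, and no suffix of $\mathsf w^-$ is steep. Their mass is at least $c(\varepsilon)\sqrt{k_\ell}$.*

*Proof.* Draw $\mathsf y$ from $\nu_\ell/k_\ell$. Draw $\mathsf t,\mathsf t'$ from $\mathbf m$ conditioned on $X\ge L_1$, with $L_1>0$. Insert $\mathsf{tyt}'$ into a geodesic word $\mathsf w^-\mathsf w^+$.

For $(a,b)\ne(0,0)$, let $\mathsf u^-$ be the $a$ letters preceding $\mathsf y$, and $\mathsf u^+$ the $b$ letters following it. Let $E_{a,b}$ be the event that $\mathsf u^-\mathsf y\mathsf u^+$ is beaten by a path with the same endpoints which uses no edge of $\mathsf u^\pm$. If the new word is not geodesic, some $E_{a,b}$ occurs.

The probability of $E_{a,b}$ depends only on the last $a':=(a-1)_+$ letters of $\mathsf w^-$ and the first $b':=(b-1)_+$ letters of $\mathsf w^+$. Call it $\chi_{a,b}$, and set $\chi_{a,b}:=0$ if one of these two subwords is steep. We claim that
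$$\nu_{a'+b'}(\chi_{a,b})\le Ce^{-L_1/2}e^{-c_2(a+b)},\quad\text{uniformly in }\ell.\tag{4.1}$$

Condition on the spines of $\mathsf u^\pm$, with displacements $x_\pm$ and energies $D_\pm$. If $\mathsf y$ has energy $D_0$ and the best competing path has energy $D'$, then $\mathbf 1_{E_{a,b}}\le e^{(D'-D_--D_0-D_+)/2}$. Use Lemma 2.1 (i) for $\mathsf y$, Cauchy–Schwarz, and domination. The $\nu_\ell$-mass of $E_{a,b}$ is then at most
$$e^{-(D_-+D_+)/2}\sum_x\sqrt{K^1_\ell(x)}\,\sqrt{K^1_{a+\ell+b}(x_-xx_+)}.$$

Let $H^-_a(x)$ be the integral of $e^{-D_-/2}$ over the allowed words $\mathsf u^-$ of displacement $x$, with $H^-_0:=\mathbf 1_{\{o\}}$. Define $H_b^+$ likewise. Because steep words are excluded, for $a\ge1$,
$$H_a^-\le e^{-L_1/2}e^{(\alpha-1/2)(\delta a+L)}K^\alpha_{a-1}*p_1,\qquad\text{so}\qquad\|H^-_a\|\le Ce^{-L_1/2-c_0a/2}.$$
The same norm bound holds for $H_b^+$. Hence
$$k_\ell\,\nu_{a'+b'}(\chi_{a,b})\le\Big\langle H_a^-*\sqrt{K^1_\ell}*H_b^+,\sqrt{K^1_{a+\ell+b}}\Big\rangle\le\|H_a^-\|\,\|H_b^+\|\,k_\ell\sqrt{k_ak_b}.$$
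Together with (2.1), this proves (4.1).

Choose $\varepsilon'$ with $\sum_{a,b}\varepsilon'e^{-c_2(a+b)/2}\le\varepsilon/4$. Call a word *dangerous* if $\chi_{a,b}>\varepsilon'e^{-c_2(a+b)/2}$ on it, for some $(a,b)$ with $a'+b'$ equal to its length. When $L_1$ is large, (4.1) shows that the empty word is not dangerous, and that Lemma 4.1 applies to dangerous words with $\lambda=0$. By Lemma 4.2, there is a set of words of length $N$, of mass at least $e^{-o(N)}$, in which at most $2\eta N$ times are covered by steep or dangerous subwords.

Call a word of length $n$ *clean* if the times $0,t,n$ are not covered in this way. Let $\pi\le k_n$ be the mass of the clean words. Each of the long words above can be cut, with one of $n$ offsets, into blocks of length $n$ of which a fraction at least $1-7\eta$ is clean. Letting $N\to\infty$ gives $1\le2\pi^{1-7\eta}k_n^{7\eta}$. Since $k_n\le k_\ell^A$,
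$$\pi\ge\tfrac14k_n^{-14\eta}\ge\tfrac14k_\ell^{-1/2}.$$

Insertion into a clean word at time $t$ produces a geodesic word with probability at least $1-\varepsilon/4$. The probability that $\mathsf y$ has a subword of energy below $-C_0\ell$ is at most $\ell^2(dk_1)^\ell e^{-C_0\ell}\le\varepsilon/4$. Outside these two exceptions the new word is good, because $\delta n/3\ge C_0\ell$. The required mass is thus at least $\frac\varepsilon2\,\mathbf m(X\ge L_1)^2\,\pi k_\ell$. $\square$

### 4.3. Proof of Proposition 1.3

Lemmas 4.3 and 4.4 give $\bar k<\infty$.

For $\zeta>0$, let $\mathcal D$ be the set of geodesic words of length $\ell$ such that
$$D\le-(\delta_--\zeta)\ell\qquad\text{and}\qquad D_t-D_s\ge-\delta_-(t-s)-\zeta\ell\ \text{ for all }s<t.$$
Since $\Psi(1-\lambda)=\lambda\delta_-+o(\lambda)$, Chernoff's bound shows that the second condition fails on a set of exponentially small mass. For fixed $\lambda$, Hölder's inequality gives $\nu_\ell(e^{-2\lambda D/\ell})\le d^{2\lambda}\bar k$. So, by (2.1) and convexity,
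$$e^{\lambda\delta_-}\le\nu_\ell(e^{-\lambda D/\ell})\le\bar ke^{\lambda(\delta_--\zeta)}+\nu_\ell(\mathcal D)e^{\lambda(\delta_-+\zeta)}+o(1).$$
Taking $e^{\lambda\zeta}=2\bar k$, we find that for large $\ell$,
$$\nu_\ell(\mathcal D)\ge1/(5\bar k).\tag{4.2}$$

Suppose that $\delta_->0$. For each $t$, Lemma 4.4 gives a set of geodesic words of length $n+\ell+2$. Its mass is at least a constant $c$ independent of $\zeta$.

Let $j:=t'-t-1\in[5\zeta\ell/\delta_-,\ell]$, and look at the letters $t+2,\dots,t'$. In the set built at $t$, they form a prefix of a word of $\mathcal D$, so their energy is at most $-\delta_-j+2\zeta\ell$. In the set built at $t'$, their energy is at least $-\delta j-L$. For large $\ell$ the two sets are therefore disjoint. This gives $\bar k\ge c\delta_-/(7\zeta)$ for all small $\zeta$, which is impossible. $\square$

**Corollary 4.5.** *Under a product of at most three measures $\nu_{n_i}$, the mass of a conflict on $[s,t]$ is at most $Ce^{-c(t-s)}$.*

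*Proof.* By domination and (1.2), for any $\lambda\in(0,\alpha]$ the probability of the conflict given the spine is at most
$$Ce^{-\lambda c_0(t-s)/\alpha}\,e^{-\lambda(D_t-D_s)}.\tag{4.3}$$
By Proposition 1.3, we can fix $\lambda<1$ with $\Psi(1-\lambda)<\lambda c_0/(2\alpha)$. Cut at $s$ and $t$, and integrate. $\square$

## 5. Mixing of the spine

Let $f$ be a function of the first $a$ letters and $g$ a function of the last $b$ letters. Define
$$Q_m^\xi(f,g):=\nu_{a+m+b}\big(f\,e^{i\xi(D_{a+m}-D_a)}\,g\big),\qquad Q_m:=Q_m^0.$$
We write $\emptyset$ for the constant $1$ on words of length $0$. Let $|Q|_2$ be the norm of such a bilinear form on $L^2(\nu_a)\times L^2(\nu_b)$, and $|Q|_\infty$ its norm on bounded functions, both maximized over $a,b$. Our forms have bounded kernels, so the Riesz–Thorin theorem gives $|Q|_2\le C|Q|_\infty^{1/2}$.

If a word is not geodesic while an overlapping prefix and suffix are, then some conflict covers the whole overlap. By Corollary 4.5, it follows that
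$$\big|Q^\xi_{m+R+m'}-Q_m^\xi\circ Q^\xi_{m'}\big|_2\le Ce^{-cR}.\tag{5.1}$$
Here $\circ$ composes the kernels by integrating the middle word against $e^{i\xi D}\nu_R$. Below, $\varepsilon_R$ stands for $Ce^{-c\sqrt R}$.

**Proposition 5.1.**

(i) *The sequence $k_n$ has a limit $\kappa$. There are probability laws $\mathbf P^+$, $\mathbf P^0$, $\mathbf P^-$ on right-infinite, two-sided and left-infinite words, with $\mathbf P^0$ stationary, such that*
$$\big|\nu_n(fhg)-\kappa\,\mathbf E^+[f]\,\mathbf E^0[h]\,\mathbf E^-[g]\big|\le\varepsilon_R.\tag{5.2}$$
*Here $f,h,g$ are bounded by $1$ and depend on a prefix, a middle window and a suffix, separated by at least $R$ letters.*

(ii) *Under $\mathbf P^0$ and under $\nu_n/k_n$, the process $(D_t)$ satisfies Donsker's theorem with zero drift and variance $\sigma^2>0$. Moreover $\nu_n(D^2)\le Cn$.*

(iii) *For $\xi$ in a compact set, $|Q_m^\xi|_2\le Ce^{-c|\xi|\sqrt m}$. In particular,*
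$$\sup_y\nu_m(D\in[y,y+1])\le Cm^{-1/2}.\tag{5.3}$$

*Proof. Step 1: an approximate renewal.* Fix a compact interval $J_0$ charged by the law of $X$. Given $M$, take $L$ large and three disjoint charged compact intervals $J_1,J_2,J_3\subset[L,\infty)$. A *seal* is a word of length $j\in(2M,3M]$ such that

- $X_1\in J_1$ and $X_j\in J_3$;
- $X_i\in J_0$ for even $i\le2M$;
- $X_i\in J_2$ for all other $i$.

Seals cannot overlap. Using independent coins, retain each seal with a probability depending on its length. Choose these probabilities so that the retained seals of each length have the same mass $q/M$ under the product of $\mathbf m$.

Decompose $Q_m^\xi(f,g)$ according to the first retained seal among the $m$ middle letters. Suppose it starts after $t\le m/2$ of these letters. Relax the geodesic condition, by asking only that the parts before and after the seal be geodesic.

The words added in this way have a conflict covering a letter of the seal. Since conflicts have length at least $2$, this conflict covers a letter of the seal with $X\ge L$. Let $w_t$ be the $\nu_t$-mass of the words with no retained seal. By (4.3), the conflicts extending $a'$ letters before the seal and $b'$ letters after it have mass at most
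$$C(M)\,e^{-\lambda L}\,q\,w_{(t-a')_+}e^{-c(a'+b')}.$$
The added mass is therefore at most $\varepsilon q\sum_{t\le m/2}w_t$, where $\varepsilon:=C'(M)e^{-\lambda L}$. We take $\varepsilon\le\frac12$.

The case $f=g=\emptyset$, $\xi=0$, together with $k_n\ge1$, gives $q\sum_tw_t\le2\bar k$. So $w_t\to0$, and the words with no retained seal starting in the first half are negligible. Uniformly in $\xi$ and in $|f|,|g|\le1$, as $m\to\infty$,
$$Q_m^\xi(f,g)=\sum_{t\le m/2}q\,w_t^\xi(f)\,\frac1M\sum_{j=2M+1}^{3M}\chi_j(\xi)\,Q^\xi_{m-t-j}(\emptyset,g)+O(\varepsilon)+o(1).\tag{5.4}$$
Here $|w_t^\xi(f)|\le\bar kw_t$, $\chi_j(0)=1$ and $|\chi_j|\le|\chi|^M$, where $\chi$ is the characteristic function of $\mathbf m(X\in\cdot\mid X\in J_0)$.

*Step 2: convergence.* This last law has no atom, so $|\chi(\xi)|<1$ for $\xi\ne0$. Taking $M$, and then $L$, large in (5.4) shows that
$$|Q_m^\xi|_2\to0,\quad\text{locally uniformly in }\xi\ne0.\tag{5.5}$$

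For $\xi=0$, the average over $j$ gives $|Q_{m+1}-Q_m|_\infty\le C/M+C\varepsilon+o(1)$. Hence $|Q_{m+1}-Q_m|_\infty\to0$. Putting this back into (5.4),
$$Q_m(f,g)=\Big(q\sum_tw^0_t(f)\Big)Q_m(\emptyset,g)+O(\varepsilon)+o(1).$$
As $\varepsilon$ is arbitrary, $\mathbf E^+[f]:=\lim_m Q_m(f,\emptyset)/k_m$ exists, uniformly in $f$. It defines a probability law whose marginal on $a$ letters is at most $\nu_a$. Define $\mathbf E^-$ by time reversal. Then $|Q_m-k_m\mathbf E^+\otimes\mathbf E^-|_2\to0$.

Now (5.1) gives $k_{m+R+m'}=c_Rk_mk_{m'}+O(e^{-cR})+o(1)$ as $m,m'\to\infty$, for some constant $c_R$. Let $m'\to\infty$ first and use $k_{n+1}-k_n\to0$. We obtain $c_Rk_m=1+O(e^{-cR})+o(1)$, so $k_m$ converges to some $\kappa$.

*Step 3: rates.* Let $\Pi:=\kappa\,\mathbf E^+\otimes\mathbf E^-$ and $e_m:=|Q_m-\Pi|_2$. Combine (5.1) with its limits as $m$, $m'$ or both tend to infinity. This gives
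$$e_{m+R+m'}\le e_me_{m'}+Ce^{-cR}.\tag{5.6}$$
Suppose that $m_1$ exceeds a large constant and that $e_m\le\frac14$ for $m\ge m_1$. By induction, $e_m\le\frac122^{-2^i}$ for $m\ge3^im_1$. Hence
$$e_m\le C\exp\big(-c\sqrt{m/m_1}\big).\tag{5.7}$$

Let $h$ be a bounded function of $b$ letters, placed after $m$ letters and before $m'$ others. By (5.7), $\nu_{m+b+m'}(h)$ converges in each of $m,m'$, uniformly in the other. Call the double limit $\kappa\,\mathbf E^0[h]$. Applying (5.7) to each of the two gaps gives (5.2).

*Step 4: proof of (ii).* Under $\mathbf P^0$, the sequence $(X_t)$ is stationary and strongly mixing at rate $\varepsilon_R$. By cutting, it has exponential moments near $0$. Limit theorems pass from $\mathbf P^0$ to $\nu_n/k_n$ by (5.2), after discarding $n^{1/4}$ letters at each end.

For $\zeta>0$, Proposition 1.3 gives $\nu_n(D\le-\zeta n)\to0$, while (4.2) gives $\nu_n(D\le\zeta n)\ge1/(5\bar k)$. By the ergodic theorem, $\mathbf E^0[X_1]=0$. The mixing rate then gives $\mathbf E^0[D_n^2]=\sigma^2n+O(1)$, and also $\nu_n(D^2)\le Cn$.

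By (5.5), $\mathbf E^0[e^{i\xi D_n}]\to0$ for $\xi\neq0$. So $D_n$ is not tight, and $\sigma>0$. Donsker's theorem holds for stationary sequences with a third moment, with $\sigma>0$, and with strong mixing coefficients whose cube roots are summable [21].

*Step 5: proof of (iii).* By (5.1), the sequence $|Q_m^\xi|_2$ also satisfies (5.6). Let $m:=\lceil K/\xi^2\rceil$ and $\xi\to0$. Drop $|\xi|^{-1/2}$ letters at each end from the exponent. Then (5.2) and (ii) give
$$|Q_m^\xi|_\infty\le\kappa e^{-\sigma^2K/2}+o(1).$$
If $K$ is large, (5.6) with $R=m$ shows that $|Q^\xi_{m'}|_2\le\frac14$ for all $m'\ge2m$. So (5.7) holds with $m_1=2m$. For $\xi$ away from $0$, use (5.5) instead. Finally, (5.3) follows from Esseen's concentration inequality. $\square$

## 6. The spine below a barrier

### 6.1. One-sided estimates

Let $a\ge0$, and let $b(t)$ be either $0$ or $4\ln(1+t)$. Put $U_t:=a+b(t)-D_t$ and $\tau:=\inf\{t:U_t<0\}$. The next lemma also holds for $-D$ and in reversed time, with the same proof.

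**Lemma 6.1.**

(i) *We have $\nu_m(\tau>m)\le C(1+a)m^{-1/2}$ and $\nu_m(U_m^2;\tau>m)\le C(1+a)^2m^{1/2}$.*

(ii) *Let $b\equiv0$, and fix $T$ and a bounded Lipschitz function $\Phi$. Uniformly over functions $|f|\le1$ of the first $T$ letters,*
$$\sqrt n\,\mathbf E^+\Big[f\,\Phi\Big(\frac{U_n}{\sigma\sqrt n}\Big);\tau>n\Big]\longrightarrow V_a(f)\,\frac{\sqrt{2/\pi}}{\sigma}\int_0^\infty\Phi(y)\,ye^{-y^2/2}\,dy,$$
*where $V_a(f):=\lim_m\mathbf E^+[fU_m;\tau>m]$. Moreover $V_a(1)>0$ for large $a$.*

*Proof.* Let $j':=j-\lceil j^{1/10}\rceil$. By (5.2) and truncation, $\mathbf E^+[fX_j;\tau>j']=O(j^{-2})$ when $j'\ge T$. Also
$$\mathbf E^+[|X_j|;j'<\tau<j]\le j^{1/10}\,\mathbf P^+(j'<\tau<j)+O(j^{-2}).$$
Consider the identity
$$\mathbf E^+[fU_m;\tau>m]=a\,\mathbf E^+[f]+\mathbf E^+[fb(\tau\wedge m)]-\sum_{j\le m}\mathbf E^+[fX_j;\tau\ge j]+\mathbf E^+[f|U_\tau|;\tau\le m].\tag{6.1}$$
Since $|U_\tau|\le X_\tau$, the last three terms are bounded by $C\,\mathbf E^+[(\tau\wedge m)^{1/5}]$, even with absolute values inside the sum.

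Let $u_m:=\mathbf P^+(\tau>m)$. Split according to whether $U_{4m}>\eta\sqrt m$. In the opposite case, cut at $2m$ and use (5.3) and (5.2). This gives
$$u_{4m}\le\frac{\mathbf E^+[U_{4m};\tau>4m]}{\eta\sqrt m}+C(\eta+m^{-1/2})(u_m+\varepsilon_m).$$
With $\eta$ small, iteration yields $\sqrt m\,u_m\le C(a+\mathbf E^+[(\tau\wedge m)^{1/5}])$. First, this gives $u_m\le C(1+a)m^{-3/10}$. Hence $\mathbf E^+[\tau^{1/5}]\le C(1+a)$, and so $u_m\le C(1+a)m^{-1/2}$. By (5.2), the first bound of (i) follows.

For the second bound, split $D_m$ into dyadic blocks. By cutting, the block $(2^i,2^{i+1}]$ has squared $L^2$ norm at most $C(1+a)2^{-i/2}2^i$ on $\{\tau>m\}$. Now add the norms.

Each term of (6.1) converges uniformly in $f$, so $V_a(f)$ exists. The bound on $u_m$ gives $\mathbf E^+[\tau^{1/5}]\le C(1+a)^{2/5}$. Thus $V_a(1)\ge a-C(1+a)^{2/5}$.

Finally let $m:=\lfloor\varepsilon n\rfloor$. For a Brownian motion $B$, put
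$$H_\varepsilon(y):=\mathbf E[\Phi(y+B_{1-\varepsilon});\ y+B>0\text{ on }[0,1-\varepsilon]].$$
Split the values of $U_m$ into unit intervals and leave a gap of $n^{1/10}$ letters after time $m$. By (5.2), Donsker's theorem and the bound on $u_m$, the left side of (ii) equals
$$\sqrt n\,\mathbf E^+\big[fH_\varepsilon(U_m/(\sigma\sqrt n));\tau>m\big]+o(1).$$
By reflection, $|H_\varepsilon(y)|\le Cy$, and $H_\varepsilon(y)/y\to\sqrt{2/\pi}\int_0^\infty\Phi(s)se^{-s^2/2}ds$ as $y,\varepsilon\to0$. By (i), the event $U_m>\varepsilon^{1/4}\sqrt n$ contributes $O(\varepsilon^{1/4})$. Let $\varepsilon\to0$. $\square$

Cut a word into thirds. Apply Lemma 6.1 (i) to the outer parts and (5.3) to the middle one. With $b(t)=4\ln(1+t)$ and $a,a'\ge0$, we obtain
$$\begin{aligned}\nu_m\big(&D_t\le a+b(t)\text{ and }D-D_{m-t}\ge-a'-b(t)\text{ for all }t,\ \ D\in[y,y+1]\big)\\&\le C(1+a)(1+a')(1+m)^{-3/2}.\end{aligned}\tag{6.2}$$

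### 6.2. Tail distribution of the maximum

Set
$$a_n:=-\tfrac32\ln n,\qquad\varphi_n(t):=\big(\tfrac32\ln n-4\ln(1+n-t)\big)_+.$$
The function $\varphi_n$ is nondecreasing and vanishes on $[0,n/2]$. It satisfies $\varphi_n(t)-\varphi_n(t-j)\le4\ln(1+j)$.

**Lemma 6.2.** *For $z\ge0$,*
$$\mathbf P\big(\exists\,t\le n:M_t>z-\varphi_n(t)\big)\le C(1+z)e^{-z}.$$
*In particular $\mathbf P(M_n>a_n+z)\le C(1+z)e^{-z}$.*

*Proof.* Count the geodesics which first cross the barrier at time $t$. Let $h$ be their distance to the barrier at time $t-1$. Then $X_t\ge h-3$. By (6.2), their expected number is at most
$$Ce^{\varphi_n(t)-z}(1+z)\,t^{-3/2}\sum_{h\ge0}(1+h)\,\mathbf m(X\ge h-3).$$
The sum $\sum_{t\le n}e^{\varphi_n(t)}t^{-3/2}$ is bounded. $\square$

Let $z\ge|x|+1$. A path of length $n$ is *$(x,z)$-admissible* if $D>a_n+x$ and $D_t\le z-\varphi_n(t)$ for all $t$. Let $\mu_n$ be the restriction of $e^{-D}\nu_n$ to admissible words. By (6.2), $\mu_n(1)\le C(x,z)$. A word is *$(T,R)$-regular* if
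$$D_t\le-4\ln t\ \text{ for }T/2\le t\le n/2,\qquad D_{n-j}\le a_n-4\ln j\ \text{ for }R\le j<n/2.$$

**Lemma 6.3.** *These two conditions fail on sets of $\mu_n$-mass at most $C(x,z)T^{-1/4}$ and $C(x,z)R^{-1/4}$ respectively. For a regular spine, viewed as fixed,*
$$\sum_{T/2\le t\le n-R}\mathbf P(M_{n-t}>a_n+x-D_t)\le C(x)(T^{-1}+R^{-1}).\tag{6.3}$$

*Proof.* Suppose that a condition fails at time $t$, and let $s:=\min(t,n-t)$. At that time the word is within $z+8\ln(1+s)$ of the barrier. Cut at $t$ and apply (6.2) to both pieces. The resulting $\mu_n$-mass is at most $C(x,z)s^{-3/2}\ln^3(1+s)$, and we sum over $t$. For (6.3), use Lemma 6.2 when $t\le n/2$ and Lemma 2.2 otherwise. $\square$

### 6.3. A sharp first moment

For $L\ge0$, let $\mathcal C_n(x,z,L)$ be the set of words such that
$$D_t\le z\ \text{ for }t\le n/2,\qquad D_t\le D+L\ \text{ for }t>n/2,\qquad x<D-a_n\le z.$$
Let $V'_L$ be the functional of Lemma 6.1 for $-D$ in reversed time.

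**Lemma 6.4.** *There is $c_*\in(0,\infty)$ with the following property. Fix $T$, $R$ and a function $0\le g\le1$ of the last $R$ letters. Uniformly over functions $0\le f\le1$ of the first $T$ letters,*
$$\nu_n\big(fg\,e^{-D};\mathcal C_n(x,z,L)\big)\longrightarrow c_*V_z(f)V'_L(g)\,(e^{-x}-e^{-z}).$$

*Proof.* Let $n_1:=\lfloor(1-\varepsilon)n/2\rfloor$ and $m:=n-2n_1$. We first drop the barrier on the $m$ middle letters. Each word added in this way falls in one of two cases.

- $D_{n_1}\ge-\varepsilon^{1/4}\sqrt n$. Apply (6.2) to the first $n_1$ letters, Lemma 6.1 (i) to the last $n/4$, and (5.3) in between. The mass is at most $C\varepsilon^{1/2}n^{-3/2}$ for large $n$.
- A partial sum of the middle block exceeds $\frac12\varepsilon^{1/4}\sqrt n$. Apply Donsker's theorem to this block, Lemma 6.1 (i) to the first and last $n/8$ letters, and (5.3) to the letters between $n/8$ and $n/4$.

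In both cases, $\limsup_n$ of $n^{3/2}$ times the mass tends to $0$ with $\varepsilon$.

Let $F_\xi$ be the product of $f$, the barrier indicator on the first $n_1$ letters, and $e^{i\xi D_{n_1}}$. Define $G_\xi$ in the same way on the last $n_1$ letters. If $h$ is integrable with compactly supported Fourier transform, then
$$\nu_n\big(F_0G_0\,h(D-a_n)\big)=\frac1{2\pi}\int\hat h(\xi)\,e^{-i\xi a_n}Q_m^\xi(F_\xi,G_\xi)\,d\xi.$$

Split the middle block into five nearly equal parts and apply (5.1) twice. The first kernel sends $F_\xi$ to a function bounded by $Q_{m/5}(F_0,\cdot)$. By (5.7) and Lemma 6.1, its $L^2$ norm is $O(n^{-1/2})$. The same holds for $G_\xi$. Proposition 5.1 (iii) then gives
$$|Q_m^\xi(F_\xi,G_\xi)|\le Cn^{-1}e^{-c|\xi|\sqrt m}+Ce^{-cm}.$$

Now take $\xi=\zeta/\sqrt n$. Removing $n^{1/10}$ letters at each end of the middle block from the exponent costs $o(1/n)$, by cutting. So (5.2) and Lemma 6.1 (ii) give
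$$n\,Q_m^\xi(F_\xi,G_\xi)\longrightarrow\frac{4\kappa\,V_z(f)V'_L(g)}{\pi\sigma^2(1-\varepsilon)}\,\mathbf E[e^{i\zeta\sigma N_\varepsilon}],\qquad N_\varepsilon:=\sqrt{\tfrac{1-\varepsilon}2}\,(\varrho'-\varrho)+\sqrt\varepsilon\,N.$$
Here $\varrho,\varrho'$ are standard Rayleigh variables, $N$ is standard Gaussian, and the three are independent. By dominated convergence,
$$n^{3/2}\,\nu_n\big(F_0G_0\,h(D-a_n)\big)\to c_\varepsilon V_z(f)V_L'(g)\int h .$$
The density of $N_\varepsilon$ at $0$ has a positive finite limit as $\varepsilon\to0$. Hence $c_\varepsilon\to c_*\in(0,\infty)$.

The usual approximation from above and below [7, §10.2] extends this to $h(y)=e^{-y}\mathbf 1_{(x,z]}(y)$. Let $\varepsilon\to0$. $\square$

## 7. Proof of Theorem 1.1

Let $T<n$ be even, let $\mathscr F_T$ be generated by the weights up to time $T$, and put
$$u_n(x):=\mathbf P(M_n\le a_n+x\mid\mathscr F_T).$$
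Among paths of length $n$ from $(0,o)$, call $\gamma$ *$T$-maximal* if no path meeting $\gamma$ at some time $t\ge T$ has larger energy. Such a path is a geodesic. Let $\Lambda(z)$ be the conditional expectation, given $\mathscr F_T$, of the number of $T$-maximal $(x,z)$-admissible paths.

**Lemma 7.1.** *We have $u_n(x)\le e^{-\Lambda(z)}$, and*
$$\limsup_{T\to\infty}\limsup_{n\to\infty}\mathbf E\big[e^{-\Lambda(z)}-u_n(x)\big]\le C(1+z)^2e^{-z}.$$

*Proof. Upper bound.* Fix a path $\gamma$, and condition on $\mathscr F_T$ and on the weights of $\gamma$. Consider two events: that $\gamma$ is $T$-maximal, and that $\gamma$ beats every path avoiding it from time $T$ on. Both are decreasing in the remaining weights. The second has probability at least $u_n(D-a_n)$. Together they make $\gamma$ the best path.

By Harris' inequality, $du_n(y)\ge u_n(y)\Lambda(dy)$. Here $\Lambda(dy)$ is the conditional mean number of $T$-maximal admissible paths with $D-a_n\in dy$. Since $u_n$ is continuous, integration over $y>x$ gives $-\ln u_n(x)\ge\Lambda(z)$.

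*Lower bound.* Sort the vertices at time $T$ into families, according to the position of their geodesic at time $T/2$. Let $\gamma^i$ be the best path of length $n$ passing through family $i$. Given $\mathscr F_T$, let $r_i$ be the probability that $\gamma^i$ has energy above $a_n+x$. Let $r_i'\le r_i$ be the probability that it is admissible and $T$-maximal. By Harris' inequality,
$$u_n(x)\ge\prod_i(1-r_i)\ge e^{-\Lambda(z)}-\sum_ir_i'r_i-\sum_i(r_i-r_i').$$
We may discard the event $\max_{t\le T}M_t>z$, whose probability is at most $e^{-z}$. Three error terms remain.

(a) *The sum $\sum_i r'_ir_i$.* Its mean is at most the $\mu_n$-integral of $r_i$, where $i$ is the family of the spine. Any geodesic to a vertex of that family follows the spine at least until time $T/2$. So $r_i$ is at most the conditional probability of the following event: for some $t\in[T/2,T]$, a path from $(t,\gamma_t)$ avoids the first $T$ edges of the spine and gains more than $a_n+x-D_t$ by time $n$. This probability is increasing in the off-spine weights. By domination and Lemma 6.3, the mean is at most $C(x,z)T^{-1/4}$.

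(b) *The path $\gamma^i$ crosses the barrier after time $T$.* For large $n$, $\varphi_n(T+t)\le\varphi_{n-T}(t)+1$. Apply Lemma 6.2 from each vertex at time $T$. By Lemma 6.1 (i) and Cauchy–Schwarz, the expected number of such families is at most
$$Ce^{-z}\,\nu_T\big(1+z-D;\ D_t\le z\text{ for all }t\big)\le C(1+z)^2e^{-z}.$$

(c) *The path $\gamma^i$ is admissible but not $T$-maximal.* Let $\gamma'$ be a better path meeting it at a time at least $T$. We may take $\gamma'$ geodesic on $[0,T]$. It belongs to another family. So the two paths separate at some time $s<T/2$ and next meet at some time $t>T$. Moreover $\gamma'$ beats $\gamma^i$ on $[s,t]$, since otherwise following $\gamma^i$ up to $t$ and then $\gamma'$ would improve $\gamma^i$ within its family.

Thus $\gamma^i$ has a conflict on $[s,t]$, while it is geodesic on $[0,T]$ and on $[T,n]$. We count such paths with the measure $e^{-D}\nu_T\otimes\nu_{n-T}$.

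If $t\le n/2$, cut at $t$. By (6.2), the last $n-t$ letters contribute at most $C(x,z)(1+z-D_t)n^{-3/2}$. Corollary 4.5 and Cauchy–Schwarz then bound the expected count by $C(x,z)\sqrt t\,e^{-c(t-s)}$. If $t>n/2$, Corollary 4.5 alone gives $C(x)n^{3/2}e^{-c(t-s)}$. The sum over $s<T/2$ and $t>T$ is at most $C(x,z)e^{-cT}$. $\square$

*Proof of Theorem 1.1.* Let $g_R$ be the indicator that the last $R$ steps of the spine form the best path of length $R$ from $(n-R,\gamma_{n-R})$. Let $\Lambda'$ be the conditional expectation, given $\mathscr F_T$, of the number of geodesics in $\mathcal C_n(x,z,L)$ with $g_R=1$.

Lemma 6.4 is uniform in $f$, so $\Lambda'$ is Cauchy in $L^1$ as $n\to\infty$. Its limit is $(e^{-x}-e^{-z})Z'$, where $Z'=Z'(z,L,T,R)$ is $\mathscr F_T$-measurable and does not depend on $x$.

We compare $\Lambda'$ with $\Lambda$. A $T$-maximal path has $g_R=1$ when $n\ge T+R$. An admissible path satisfying the second regularity condition with parameter $R'$ lies in $\mathcal C_n(x,z,L)$ once $L\ge z+|x|+4\ln(1+R')$. By Lemma 6.3, uniformly in $T$ and $R$,
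$$\limsup_{n\to\infty}\mathbf E[(\Lambda(z)-\Lambda')_+]\to0\quad\text{as }L\to\infty.$$

Conversely, a geodesic counted by $\Lambda'$ is $(x,z+L)$-admissible. Suppose it is not $T$-maximal. Then a better path leaves it for the last time at some $t\in[T,n-R)$, and gains more than $a_n+x-D_t$ afterwards. By domination and Lemma 6.3,
$$\mathbf E[(\Lambda'-\Lambda(z+L))_+]\le C(x,z,L)(T^{-1/4}+R^{-1/4}).$$

All these estimates are locally uniform in $x$. Apply the upper bound of Lemma 7.1 with $z+L$, and its lower bound with $z$. Take $z$ large, then $L$, then $T$ and $R$. This produces times $T_j\uparrow\infty$ and $\mathscr F_{T_j}$-measurable variables $Z_j\ge0$ such that, for every $x$,
$$\lim_{j\to\infty}\limsup_{n\to\infty}\mathbf E\big|\mathbf P(M_n\le a_n+x\mid\mathscr F_{T_j})-\exp(-e^{-x}Z_j)\big|=0.\tag{7.1}$$

Let $\Theta$ be a weak limit point in $L^2$ of the indicators $\mathbf 1_{\{M_n\le a_n\}}$. By (7.1), $\mathbf E[\Theta\mid\mathscr F_{T_j}]-e^{-Z_j}\to0$ in $L^1$. By martingale convergence, $Z_j$ tends in probability to $Z:=-\ln\Theta\in[0,\infty]$. Then (7.1) gives
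$$\mathbf P(A,\ M_n\le a_n+x)\longrightarrow\mathbf E[\exp(-e^{-x}Z);A],\tag{7.2}$$
first for $A\in\bigcup_T\mathscr F_T$, and then for every event by approximation. Lemma 6.2 shows that $Z<\infty$ almost surely.

It remains to show that $Z>0$. Take $z$ and $L$ with $V_z(1)V'_L(1)>0$. By Lemma 6.4, the expected number of geodesics in $\mathcal C_n(0,z,L)$ is bounded below. Keep only those from which no off-spine path, leaving at a time in $[T,n-R]$, ends above $a_n$. By Lemma 6.3 and domination, their expected number is still bounded below when $T$ and $R$ are large.

Two kept geodesics which agree up to time $T$ must agree up to time $n-R$. So there are at most $d^{T+R}$ of them. Hence $\liminf_n\mathbf P(M_n>a_n)>0$, that is, $\mathbf P(Z>0)>0$.

Finally, let $M_n^{(t)}$ be the best energy of a path from $\{t\}\times S^t$ to time $n$. It is independent of $\mathscr F_t$, and $|M_n-M_n^{(t)}|\le\max_{y\in S^t}|D_t(y)|$. For $A\in\mathscr F_t$, (7.2) therefore gives
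$$\mathbf P(A,\ Z=0)=\lim_{x\to-\infty}\limsup_{n\to\infty}\mathbf P(A)\,\mathbf P(M_n^{(t)}\le a_n+x)=\mathbf P(A)\,\mathbf P(Z=0).$$
So $\{Z=0\}$ is independent of every $\mathscr F_t$, and its probability is $0$ or $1$. It must be $0$. Since $L_n=vn+M_n/\beta$, (7.2) is the statement of the theorem. $\square$

## Appendix. Notation

- $D_n(x)$, $M_n$: normalized passage times to $x$ and to a free endpoint.
- $K_n^\theta$, $k_n(\theta)$, $\Psi$: exponential moments of $D_n(\cdot)$, their sum, and its growth rate.
- $\mathbf m$, $\nu_n$: size-biased measures on letters and on geodesic words.
- $X_t$, $D_t$, $D$: energies of the spine, their partial sums, and their total.
- $\mathbf P^+$, $\mathbf P^0$, $\mathbf P^-$: limit laws of the beginning, bulk and end of a long word.
- $a_n$, $\varphi_n$, $\mu_n$: centering, barrier, and mean measure of admissible geodesics.
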